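\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{introdefinition}{Definition}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\En}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Embeddings of unimodular hyperbolic triangulations]{Embeddings of unimodular hyperbolic triangulations: distortion, singularity and energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Angel, Hutchcroft, Nachmias and Ray asked how the circle packing of a unimodular hyperbolic triangulation compares with its other embeddings. For every finite mean degree $m>6$, we show that the conformal embedding and the circle packing differ by a homeomorphism of the closed disk. In almost every direction it multiplies large hyperbolic distances by a constant between $1$ and $\sqrt{m/(m-6)}$, and its boundary map is either M\"obius or singular. For the Poisson--Delaunay triangulation of any intensity, the boundary maps between the Delaunay embedding, the conformal embedding and the circle packing are all singular. In particular, no circle packing stays at a stationary distance from the Poisson points.

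The distortion bound rests on a Schwarz lemma that compares the packing with a surface glued from ideal triangles. The lemma also settles a second problem of the same authors: the circle centers have finite Dirichlet energy when the degree has a finite moment of order $3/2$, and no smaller moment suffices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An infinite triangulation of the plane has two classical canonical drawings. One is its circle packing. The other is obtained by gluing equilateral triangles and uniformizing the resulting Riemann surface. For an ergodic unimodular triangulation whose mean degree is finite and larger than six, both drawings fill the hyperbolic plane \cite{AHNR16,AHNR18}. The Delaunay triangulation of a hyperbolic Poisson process has a third drawing, given by the points themselves.

In the problem on other embeddings in the last section of \cite{AHNR16}, Angel, Hutchcroft, Nachmias and Ray asked two questions. Can the large-scale distortion between the conformal embedding and the circle packing be controlled in the unimodular setting? How does the Poisson--Delaunay drawing differ from the circle packing, and can the packing be chosen so that the distance from a point to the center of its circle is stationary?

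We answer both questions. The distortion is bounded, in almost every direction, by an explicit function of the mean degree. No other moment is assumed. For the Poisson--Delaunay triangulation, the distance from a point to its circle grows linearly, whichever packing is chosen.

\subsection{Conformal embeddings and circle packings}
Throughout, a \emph{triangulation} $G$ is a simple, locally finite triangulation of the oriented plane, with vertex set $V$. Let $S(G)$ be the Riemann surface obtained by making each face a unit equilateral triangle. The unit disk $\D$ carries the hyperbolic distance $d$ of curvature $-1$, and $\Gamma$ is its group of orientation-preserving isometries.

An \emph{embedding} is an orientation-preserving homeomorphism $f:S(G)\to\D$ that is locally bi-Lipschitz away from $V$. The \emph{conformal embedding} $w$ is the uniformizing map. The \emph{packing embedding} $z$ sends each vertex to the hyperbolic center of its circle; Theorem~\ref{thm:schwarz} specifies it on the faces. Both are determined by $G$ up to $\Gamma$.

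\begin{introdefinition}[stretch]
The embedding $f_1$ is \emph{comparable} to $f_2$, with \emph{stretch} $\tau=\tau(f_1,f_2)$, if $\Psi=f_2\circ f_1^{-1}$ extends to a homeomorphism of $\overline\D$, with boundary map $\varphi$, and for Lebesgue almost every $\xi\in\partial\D$,
\begin{align}
\frac{d(0,\Psi(x))}{d(0,x)}&\longrightarrow\tau
&&\text{as $x\to\xi$ non-tangentially},\label{eq:stretch}\\
\frac{\log|\varphi(\eta)-\varphi(\xi)|}{\log|\eta-\xi|}&\longrightarrow\tau
&&\text{as $\eta\to\xi$ in $\partial\D$}.\label{eq:exponent}
\end{align}
\end{introdefinition}

This property is unchanged when either embedding is composed with an element of $\Gamma$. The map $\varphi$, and hence $\tau$, depends only on the positions of the vertices.

\begin{theorem}[Distortion bound]\label{thm:distortion}
Let $(G,\rho)$ be an ergodic unimodular random triangulation with $6<m:=\E[\deg(\rho)]<\infty$. Almost surely $w$ and $z$ are comparable in both directions. The stretches are deterministic, and
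\[
1\le\tau(w,z),\ \tau(z,w)\le\sqrt{\frac{m}{m-6}}.
\]
Either both stretches equal $1$ and $\varphi$ is M\"obius, or both exceed $1$ and $\varphi$ is singular.
\end{theorem}

Thus the two drawings define the same compactification of $G$. In particular, the results of \cite{AHNR16} on convergence of random walk and on the Poisson boundary hold for the conformal embedding as well.

\subsection{The Poisson--Delaunay triangulation}
Let $\Pi$ be a Poisson process in $\D$ with intensity $\lambda$ times hyperbolic area. Let $G$ be the Delaunay triangulation of $\Pi\cup\{0\}$, rooted at $0$. Its drawing by geodesic triangles gives an embedding $p$ with $p(v)=v$ on vertices.

\begin{theorem}[Singularity of the three embeddings]\label{thm:poisson}
For every $\lambda>0$, almost surely any two of $p,z,w$ are comparable, with deterministic stretch strictly larger than $1$ and singular boundary map. Moreover, almost surely the following hold for every circle packing $z$ of $G$ with carrier $\D$.
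\begin{enumerate}
\item For almost every $\xi$, we have $d(v,z(v))/d(0,v)\to1+\tau(p,z)$ as the vertex $v$ tends to $\xi$ non-tangentially.
\item For almost every path $(X_n)$ of simple random walk,
\[
\liminf_{n\to\infty}\frac{d(X_n,z(X_n))}{n}>0.
\]
\end{enumerate}
Consequently no choice of packing, even a randomized one, makes $d(v,z(v))$ stationary.
\end{theorem}

Here stationarity may mean either that the marks $d(v,z(v))$ are unimodular, or that they form an isometry-invariant marking of the Poisson process.

\subsection{Embeddings of finite energy and a Schwarz lemma}
Both theorems use a general comparison principle. Let $C(v)\subset S(G)$ be the set of points whose largest barycentric coordinate is the one at $v$. For a unimodular triangulation with an embedding $f$, given up to $\Gamma$, put
\[
A(f)=\E\bigl[\area f(C(\rho))\bigr],\qquad
\En(f)=\E\int_{C(\rho)}\|Df\|^2 .
\]
The norm is the operator norm, with the hyperbolic metric on the target. The integral is the same for all conformal metrics on $S(G)$, and $0<A(f)\le\En(f)$.

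\begin{theorem}[Comparison theorem]\label{thm:comparison}
Let $(G,\rho,f_1,f_2)$ be ergodic and unimodular, with $\En(f_1),\En(f_2)<\infty$. Almost surely $f_1$ is comparable to $f_2$, with a deterministic stretch
\[
1\le\tau\le\frac{\sqrt{\En(f_1)\En(f_2)}}{A(f_1)}.
\]
If $\tau=1$, then $\varphi$ is M\"obius. If $\tau>1$, then $\varphi$ is singular, and the image of Lebesgue measure under $\varphi$ has exact dimension $1/\tau$.
\end{theorem}

To apply this, we need an energy bound for the packing that does not deteriorate at vertices of large degree. Let $X(G)$ be the cusped surface obtained by replacing the faces of $G$ with ideal hyperbolic triangles, glued without shear. It is conformally equivalent to $S(G)\setminus V$.

\begin{theorem}[Schwarz lemma]\label{thm:schwarz}
Suppose that $G$ has a circle packing with carrier $\D$. There is an embedding $z$ that sends vertices to the hyperbolic centers of their circles, sends faces to geodesic triangles, and is $1$-Lipschitz on $X(G)$. Its restriction to a face depends only on the three circles of that face. The hyperbolic radii satisfy $2\pi\sinh h(v)\le\deg(v)$.
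\end{theorem}

\subsection{The Dirichlet energy of the centers}
Let $c(v)$ be the Euclidean center of the circle of $v$. When degrees are bounded, $\sum_{u\sim v}|c(u)-c(v)|^2$ is finite \cite{BS96}. Another problem in the last section of \cite{AHNR16} asks whether this remains true for unimodular triangulations. The answer is negative in general, and we find the critical moment.

\begin{theorem}[Sharp moment condition]\label{thm:energy}
Let $(G,\rho)$ be an ergodic unimodular triangulation, packed with carrier $\D$. If $\E[\deg(\rho)^{3/2}]<\infty$, then $\sum_{u\sim v}|c(u)-c(v)|^2<\infty$ almost surely. For every $q<3/2$ there is such a triangulation with $\E[\deg(\rho)^q]<\infty$ for which the sum is almost surely infinite.
\end{theorem}

\subsection{Background and related work}
Existence and uniqueness of infinite circle packings are due to He and Schramm \cite{HS93,Sch91}. Unimodular random graphs were developed by Aldous and Lyons \cite{AL07}. Angel, Hutchcroft, Nachmias and Ray \cite{AHNR16,AHNR18} showed that the mean degree determines both the packing type and the conformal type. Our area formulas are instances of their principle that average curvature does not depend on the geometric realization. The hyperbolic Poisson--Delaunay triangulation was studied in \cite{BPP18,BS01}.

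Previous comparisons of these embeddings concern the Euclidean regime, where they agree on large scales. Ivrii and Markovi\'c \cite{IM19} proved that the packing of a dense random Delaunay triangulation approximates a conformal map. Holden and Yu \cite{HY26} proved convergence of tree-weighted maps to Liouville quantum gravity under both circle packing and uniformization.

For closed surfaces, the alternative between M\"obius and singular boundary maps is due to Mostow \cite{Mos73}. The inequality $\tau\ge1$, with its equality case, is then Thurston's theorem on the length of a random geodesic; see \cite{Bon88}. The closest result in a measured setting is that of Bader, Furman and Sauer \cite{BFS13}. Using bounded cohomology, they obtain circle homeomorphisms from integrable self-couplings of $\mathrm{PGL}_2(\R)$. We construct the boundary map directly, because we need the extension to the closed disk and the exponent.

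Theorem~\ref{thm:schwarz} is a pointwise relative of the discrete Schwarz--Pick lemma of Beardon and Stephenson \cite{BeSt91}. The surface $X(G)$ is the one used by Brooks and Makover \cite{BM04}. The idea that a conformal map creates few defects in a Poisson--Delaunay triangulation is due to Benjamini and Schramm \cite{BS98}. We use it near the circle at infinity, where it yields deformations with no defects at all.

\medskip
\noindent\textbf{Organization of the paper.}
Section~2 contains the preliminaries. Theorem~\ref{thm:comparison} is proved in Section~3, Theorems~\ref{thm:schwarz} and~\ref{thm:distortion} in Section~4, Theorem~\ref{thm:poisson} in Section~5, and Theorem~\ref{thm:energy} in Section~6. Section~7 lists remaining questions.

\section{Preliminaries}

\subsection{Unimodular triangulations}
A random rooted triangulation is \emph{unimodular} if it satisfies the mass transport principle
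\[
\E\sum_vF(\rho,v)=\E\sum_vF(v,\rho)
\]
for every nonnegative measurable function $F$ of the doubly rooted isomorphism class. The identity extends to signed $F$ with $\E\sum_v|F(\rho,v)|<\infty$. The law is \emph{ergodic} if events that do not depend on the root are trivial. When the mean degree is finite, biasing by $\deg(\rho)$ makes the environment seen from simple random walk stationary \cite{AL07}.

The same definitions apply to $(G,\rho,f_1,f_2)$. Here each $f_i$ is taken up to $\Gamma$ and is encoded by the distance that it pulls back to $S(G)$. The packing is a measurable function of $G$ \cite{AHNR16}. So is $w$, because the Poincar\'e metric of $S(G)$ is the decreasing limit of the Poincar\'e metrics of an exhaustion. We use the following results.

\begin{theorem}[\cite{AHNR16,AHNR18,HS93,Sch91}]\label{thm:known}
Let $(G,\rho)$ be an ergodic unimodular triangulation of finite mean degree $m$. If $m=6$, it has no packing with carrier $\D$. Otherwise $m>6$, and almost surely the following hold.
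\begin{enumerate}
\item $S(G)$ is conformally equivalent to $\D$, and $G$ has a circle packing with carrier $\D$, unique up to isometries.
\item If also $\E[\deg(\rho)^3]<\infty$, then $z(X_n)$ converges to a point $\Xi\in\partial\D$ whose conditional law given $G$ has full support and no atoms, and $d(z(\rho),z(X_n))/n$ has a positive limit.
\end{enumerate}
\end{theorem}

We also use Moore's theorem \cite{Moo66}: in an ergodic probability-preserving action of $\Gamma$, every hyperbolic element acts ergodically.

\subsection{The stationary version}
Let $(G,\rho,f_1,f_2)$ be ergodic and unimodular, with $A=A(f_1)<\infty$. Write $\omega=(G,f_1,f_2)$ for the unrooted triple in which $f_1$ is an actual map and $f_2$ is still taken up to $\Gamma$. Put $g\omega=(G,g\circ f_1,f_2)$. Normalize Haar measure on $\Gamma$, which is bi-invariant, so that $g\mapsto g^{-1}0$ sends it to hyperbolic area. Define a probability measure $\Q$ by
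\begin{equation}\label{eq:Q}
\E_\Q F=\frac1A\,\E\int_\Gamma\one\{g^{-1}0\in f_1(C(\rho))\}\,F(g\omega)\,dg.
\end{equation}
By right invariance, the integral does not depend on the representative of $f_1$.

\begin{lemma}\label{lem:Q}
The measure $\Q$ is $\Gamma$-invariant and ergodic, and it agrees with $\PP$ on $\Gamma$-invariant events. If $\Phi(v,t)\ge0$ is a function of $t$ and of the quadruple rooted at $v$, then
\begin{equation}\label{eq:campbell}
\E_\Q\sum_v\Phi\bigl(v,d(0,f_1(v))\bigr)=\frac{2\pi}A\,\E\int_0^\infty\Phi(\rho,t)\sinh t\,dt.
\end{equation}
\end{lemma}

\begin{proof}
Fix $k\in\Gamma$ and send from $u$ to $v$ the mass
\[
\int_\Gamma\one\{g^{-1}0\in f_1(C(u))\}\,\one\{(kg)^{-1}0\in f_1(C(v))\}\,F(kg\omega)\,dg.
\]
The expected outgoing mass is $A\,\E_\Q F(k\omega)$. By left invariance, the expected incoming mass is $A\,\E_\Q F$. This proves invariance. A $\Gamma$-invariant event is a root-independent event of the quadruple. It therefore has $\PP$-probability $0$ or $1$, and by \eqref{eq:Q} the same $\Q$-probability. For \eqref{eq:campbell}, send the mass $\int_{f_1(C(u))}\Phi(v,d(x,f_1(v)))\,d\area(x)$ from $u$ to $v$.
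\end{proof}

\subsection{Three deterministic lemmas}
The first lemma is a special case of Kaimanovich's criterion \cite{Kai89}.

\begin{lemma}\label{lem:ray}
If $d(y_n,y_{n+1})=o(n)$ and $d(y_0,y_n)/n\to\tau>0$, then there is a unit-speed ray $\sigma$ from $y_0$ with $d(y_n,\sigma(\tau n))=o(n)$. In particular $y_n$ converges to the endpoint of $\sigma$.
\end{lemma}

\begin{proof}
The segment $[y_n,y_{n+1}]$ subtends an angle at most $e^{-\tau n+o(n)}$ at $y_0$. So the directions converge, with an error of the same order. Two points at distance $r$ from $y_0$ that subtend the angle $\theta$ are at distance $2\operatorname{arsinh}(\sinh r\sin(\theta/2))$. Here this is $o(n)$.
\end{proof}

\begin{lemma}\label{lem:extend}
Let $\Psi$ be a homeomorphism of $\D$. Suppose that the radii ending in a dense subset of $\partial\D$ are mapped to arcs that converge to pairwise distinct points of $\partial\D$. Then $\Psi^{-1}$ extends continuously to $\overline\D$.
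\end{lemma}

\begin{proof}
Otherwise $\Psi^{-1}$ has two cluster values $\xi\ne\xi'$ at some $\eta\in\partial\D$, and both lie in $\partial\D$. Choose four of the given radii so that $\xi$ and $\xi'$ lie in the open boundary arcs of two non-adjacent sectors. The four image arcs cut $\D$ into four Jordan domains, which are the images of the sectors. The closures of non-adjacent domains meet only at $\Psi(0)$. But $\eta$ belongs to two such closures.
\end{proof}

\begin{lemma}\label{lem:singular}
Suppose that $f_1$ is comparable to $f_2$ with stretch $\tau>1$. Then $\varphi$ is singular, and the image of Lebesgue measure has exact dimension $1/\tau$. For every isometry $g$ and almost every $\xi$, we have $d(x,g\Psi(x))/d(0,x)\to1+\tau$ as $x\to\xi$ non-tangentially.
\end{lemma}

\begin{proof}
Let $\xi$ satisfy \eqref{eq:stretch} and \eqref{eq:exponent}. Then $\varphi'(\xi)=0$, and the arc of radius $s$ about $\varphi(\xi)$ has a preimage of length $s^{1/\tau+o(1)}$. This gives the first two claims. If $g\varphi$ fixes $\xi$, then \eqref{eq:exponent} shows that $\xi$ is an isolated fixed point. This happens for only countably many $\xi$. For the other $\xi$, the points $x$ and $g\Psi(x)$ have distinct limits. Hence $d(x,g\Psi(x))=d(0,x)+d(0,\Psi(x))+O(1)$.
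\end{proof}

\section{Comparison theorem}

In this section we prove Theorem~\ref{thm:comparison}. Its conclusions are $\Gamma$-invariant, so we work under $\Q$. Replacing $\omega$ by $g\omega$ replaces $\Psi$ by $\Psi\circ g^{-1}$. Hence $d^*(x,y)=d(\Psi(x),\Psi(y))$, the norm $\|D\Psi\|$ and the Jacobian $J_\Psi$ have $\Gamma$-invariant laws.

\subsection{Linear growth}
A $2\times2$ matrix $M$ of positive determinant satisfies $\|M^{-1}\|\det M=\|M\|$. A change of variables and the Cauchy--Schwarz inequality therefore give
\begin{equation}\label{eq:K}
\begin{aligned}
K:=\E_\Q\|D\Psi(0)\|&=\frac1A\,\E\int_{f_1(C(\rho))}\|D\Psi\|\\
&\le\frac1A\,\E\int_{C(\rho)}\|Df_1\|\,\|Df_2\|\le\frac{\sqrt{\En(f_1)\En(f_2)}}A .
\end{aligned}
\end{equation}
By invariance and Fubini's theorem, a fixed geodesic almost surely avoids $f_1(V)$, and $\Psi$ is differentiable at almost all of its points. Thus $\E_\Q d^*(x,y)\le Kd(x,y)$.

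A Jordan domain compactly contained in $\D$ has the same diameter as its boundary. Averaging the lengths of the curves $\Psi(\partial B(x,s))$ over $s\in[R,R+1]$, we obtain
\[
\diam\Psi(B(x,R))\le\int_{B(x,R+1)}\|D\Psi\|.
\]
The right side has finite mean. So for a fixed unit-speed geodesic $\gamma$, the Borel--Cantelli lemma gives, almost surely for all $R$,
\begin{equation}\label{eq:small}
\diam\Psi(B(\gamma(n),R))=o(n).
\end{equation}
The theorems of Kingman and Moore give a constant $\tau\le K$ such that $d^*(\gamma(0),\gamma(n))/n\to\tau$ almost surely. It is the same for all $\gamma$, because $\Gamma$ is transitive on unit-speed geodesics. Together with \eqref{eq:small}, this proves \eqref{eq:stretch} almost surely for each fixed $\xi$.

We claim that $\tau\ge1$. Choose $\delta>0$ with $\Q(J_\Psi(0)\ge\delta)\ge3/4$, and fix $\eps>0$. Call $x$ good if $J_\Psi(x)\ge\delta$ and $d^*(0,x)\le(\tau+\eps)d(0,x)$. Every $x$ outside some bounded set is good with probability at least $1/2$. The good points of $B(0,r)$ are mapped injectively into a ball of radius $(\tau+\eps)r$. Taking expectations,
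\[
\area B(0,(\tau+\eps)r)\ge\frac\delta2\bigl(\area B(0,r)-O(1)\bigr).
\]
Letting $r\to\infty$ gives $\tau+\eps\ge1$.

\subsection{The boundary homeomorphism}
Fix $\xi\in\partial\D$ and a geodesic $\gamma$ ending at $\xi$. By Lemma~\ref{lem:ray} and \eqref{eq:small}, $\Psi$ almost surely has a non-tangential limit $\varphi(\xi)\in\partial\D$ at $\xi$.

Fix also $\xi'\ne\xi$, and let $\gamma$ run from $\xi'$ to $\xi$. On the event $\varphi(\xi)=\varphi(\xi')$, the sequences $\Psi(\gamma(n))$ and $\Psi(\gamma(-n))$ follow the same ray at the same speed. On this event, therefore, $d^*(\gamma(-n),\gamma(n))=o(n)$. But this variable has the law of $d^*(\gamma(0),\gamma(2n))$, so after division by $n$ it tends to $2\tau$ in probability. Hence $\varphi(\xi)\ne\varphi(\xi')$ almost surely.

Apply this to a countable dense set of points. By Lemma~\ref{lem:extend}, $\Psi^{-1}$ extends continuously to $\overline\D$. This is an invariant event, so it holds $\PP$-almost surely. The hypotheses are symmetric in $f_1$ and $f_2$, so $\Psi$ also extends continuously. The two extensions are mutually inverse.

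\subsection{The exponent and the equality case}
Pass to the upper half-plane and normalize $\Psi$ by $\varphi(\infty)=\infty$. Then $\varphi$ is an increasing homeomorphism of $\R$, defined up to postcomposition with increasing affine maps. Its law is invariant under precomposition with such maps. Put
\[
\ell(s)=\varphi(s)-\varphi(0),\qquad
\beta_n=\frac{\ell(2^{-n-1})}{\ell(2^{-n})},\qquad
y_n=\varphi(0)+i\,\ell(2^{-n}).
\]
The sequence $\beta_n\in(0,1)$ is stationary, and it is ergodic by Moore's theorem. Birkhoff's theorem gives
\[
\frac{d(y_0,y_n)}n=-\frac1n\log\frac{\ell(2^{-n})}{\ell(1)}\longrightarrow\E_\Q[-\log\beta_0]\in(0,\infty].
\]
The law of $d(y_n,\Psi(i2^{-n}))$ does not depend on $n$, and $d^*(i,i2^{-n})/n\to\tau\log2$. Therefore
\[
\E_\Q[-\log\beta_0]=\tau\log2 .
\]
By monotonicity, $\log\ell(s)/\log s\to\tau$ almost surely as $s\downarrow0$. The same argument applies to $\ell^-(s)=\varphi(0)-\varphi(-s)$. This proves \eqref{eq:exponent} almost surely for each fixed $\xi$. By Fubini's theorem, $f_1$ is almost surely comparable to $f_2$ with stretch $\tau$.

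By translation invariance, $1-\beta_0$ has the law of $\ell^-(1/2)/\ell^-(1)$. Hence
\[
\tau\log4=\E_\Q\bigl[-\log\bigl(\beta_0(1-\beta_0)\bigr)\bigr].
\]
If $\tau=1$, this forces $\beta_0=1/2$ almost surely. By affine invariance, $\varphi$ then preserves the midpoint of every interval with rational endpoints, so it is affine. If $\tau>1$, Lemma~\ref{lem:singular} applies. This completes the proof of Theorem~\ref{thm:comparison}.\qed

\section{Schwarz lemma and distortion}

\subsection{Proof of Theorem \ref{thm:schwarz}}
Take the conformal map from an equilateral triangle onto an ideal triangle that matches the vertices. It commutes with the symmetries of the triangles. By reflection, these maps identify $S(G)\setminus V$ conformally with $X(G)$. The cell $C(v)$ contains one third of each ideal triangle at $v$.

Three mutually tangent horodisks cut an ideal triangle in $\D$ into three cusp sectors and a central interstice $I$. Each horocyclic side of $I$ has length $1$. For a face of $G$, let $M$ be the M\"obius map of the sphere that takes the three horodisks to the three packed disks, and takes $I$ to their interstice.

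\begin{lemma}\label{lem:interstice}
In the hyperbolic metric of $\D$, we have $\|DM\|\le1$ on $\overline I$.
\end{lemma}

\begin{proof}
The three horodisks bound a second interstice $I'$ on the sphere. The complement $B_0$ of $\D$ is the round disk in $\overline{I'}$ tangent to all three. The complement $B$ of $M^{-1}(\D)$ is also a round disk in $\overline{I'}$. We must show that, at each interior point $x$ of $I$, the Poincar\'e density of the complement of $B$ is at most that of the complement of $B_0$.

Send $x$ to $\infty$ by a M\"obius map. In the coordinate $1/\zeta$, the density at $\infty$ of the complement of a disk is twice its radius. Now $I'$ is the bounded gap between three externally tangent Euclidean disks. A disk in this gap that misses one of the three can be moved away from the other two and then enlarged. So the largest disk in the gap is $B_0$, as required.
\end{proof}

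Define $z=M$ on each interstice. The cusp sectors at a vertex $v$ of degree $n$ form the cylinder $(\R/n\mathbb Z)\times[0,\infty)$ with metric $e^{-2t}ds^2+dt^2$. We call it the \emph{cusp region} of $v$. On its boundary, $z$ is already a piecewise smooth, bi-Lipschitz parametrization of the circle of $v$. Let $\theta(s)$ be the polar angle of this parametrization about the hyperbolic center, and let $h=h(v)$. Lemma~\ref{lem:interstice} gives $\theta'(s)\sinh h\le1$. Integrating, we get $2\pi\sinh h\le n$.

Send $(s,t)$ to the point with polar coordinates $(R(t),\theta(s))$, where
\[
\sinh R(t)=e^{-t}\sinh h.
\]
The singular values of this map are $|R'|=\tanh R\le1$ and $e^t\theta'\sinh R=\theta'\sinh h\le1$. It sends the cusp region onto the punctured disk of $v$. The disks and interstices tile $\D$, so we obtain a homeomorphism $z:S(G)\to\D$. Near any point other than a vertex it consists of finitely many bi-Lipschitz pieces, so it is an embedding. The image of a face is an interstice together with three circular sectors, which is the geodesic triangle spanned by the centers.\qed

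\subsection{Mean areas}
\begin{lemma}\label{lem:area}
Let $(G,\rho,f)$ be unimodular with finite mean degree $m$. If $f$ sends faces to geodesic triangles, or if $f$ is conformal, then $A(f)=\pi(m-6)/3$.
\end{lemma}

\begin{proof}
In the geodesic case we transport angles as in \cite{AHNR16}. Sharing the area of each part of a face equally among its three vertices gives $A(f)=\frac13\E\sum_{T\ni\rho}\area f(T)$. The area of $f(T)$ is $\pi$ minus its angle sum. Sharing each angle in the same way gives $A(f)=\pi m/3-2\pi$.

Now let $f$ be conformal. Write the pulled-back metric as $e^{2u}$ times the flat metric, so that $\Delta u=e^{2u}$ away from $V$. Let $b_v$ be the barycentric coordinate of $v$, and put
\[
\chi_v=\frac{(b_v-1/4)_+}{\sum_{v'}(b_{v'}-1/4)_+}.
\]
This partition of unity is uniformly Lipschitz, and $\chi_v=1$ where $b_v\ge3/4$. Each point where some $\nabla\chi_v\ne0$ is the center of an embedded flat disk of a universal radius $r_0$. Normalize $f$ to vanish at that point. Bieberbach's inequality gives $|\nabla u|=|f''/f'|\le4/r_0$ there.

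Let $v$ have degree $n$, and let $r$ be the flat distance to $v$. A conformal coordinate at $v$ has modulus $r^{6/n}$. So $u-(6/n-1)\log r$ is smooth in that coordinate, and the flux of $\nabla u$ out of a small circle about $v$ tends to $\pi(6-n)/3$. Green's formula gives
\[
\int\chi_ve^{2u}=\frac\pi3(n-6)-\sum_{v'\sim v}\int(\chi_{v'}\nabla\chi_v-\chi_v\nabla\chi_{v'})\cdot\nabla u .
\]
The summands are bounded and antisymmetric in $v,v'$. Since $m<\infty$, their sum has mean zero at the root. Finally, the transport $\int_{C(v')}\chi_ve^{2u}$ shows that $\E\int\chi_\rho e^{2u}=A(f)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:distortion}}
Lemma~\ref{lem:area} and the conformality of $w$ give
\[
A(z)=A(w)=\En(w)=\pi(m-6)/3.
\]
Compute $\En(z)$ in the metric of $X(G)$. There $\|Dz\|\le1$, and $C(\rho)$ has area $\pi\deg(\rho)/3$. Hence $\En(z)\le\pi m/3$. Apply Theorem~\ref{thm:comparison} to $(w,z)$ and to $(z,w)$. The two boundary maps are mutually inverse, so either both are M\"obius or neither is.\qed

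\section{Poisson--Delaunay triangulations}

Three points span a Delaunay face when they lie on the boundary of an empty open hyperbolic disk. Almost surely no four points of $\Pi$ are cocircular and the faces form a triangulation. The triangulation of $\Pi\cup\{0\}$, with its drawing, is unimodular \cite{BPP18}. By Mecke's formula \cite{LP18}, a $\Gamma$-invariant property holds almost surely for $\Pi$ if and only if it does for $\Pi\cup\{0\}$. In particular the rooted triangulation is ergodic. Constants in this section may depend on $\lambda$.

\subsection{Energy of the Delaunay embedding}
Every disk of radius $r>1$ that meets $B(0,L)$ contains one of $C_Le^r$ fixed disks of radius $r-1$. So the probability that some such disk is empty is at most $C_L\exp(r-ce^r)$. It follows that almost surely no horodisk is empty. If $R(a)$ denotes the largest circumradius of a face at $a$, then in $\Pi\cup\{0\}$,
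\begin{equation}\label{eq:tail}
\PP(R(0)>r)\le C\exp(r-ce^r).
\end{equation}
The neighbors of $0$ lie within distance $2R(0)$. By \eqref{eq:tail} and the Cauchy--Schwarz inequality, $\deg(0)e^{R(0)}$ has finite moments of all orders.

We define $p$ on a face in the hyperboloid model. If the vertices are $x_1,x_2,x_3$, send the point with barycentric coordinates $(b_i)$ to
\[
y=Y/\sqrt{-\langle Y,Y\rangle},\qquad Y=\textstyle\sum_ib_ix_i .
\]
We have $-\langle Y,Y\rangle\ge1$, and the component of $x_i$ orthogonal to $y$ has norm $\sinh d(x_i,y)$. Thus $\|Dp\|\le Ce^{2R(0)}$ on the faces at $0$, and $\En(p)<\infty$.

Mecke's formula gives $A(p)=1/\lambda$. So Lemma~\ref{lem:area} gives the known value $m=6+3/(\pi\lambda)$. Theorem~\ref{thm:comparison} now applies to any two of $p,z,w$. To prove that their stretches exceed $1$, we must exclude M\"obius boundary maps.

\subsection{Intersection angles}
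Let $e=ab$ be an edge, with positively oriented faces $abc$ and $bax$. Using Euclidean angles, put
\[
\Theta(e)=\pi-\angle acb-\angle bxa=\pi-\arg\frac{(b-c)(a-x)}{(a-c)(b-x)} .
\]
This is the intersection angle of the two circumcircles. It is invariant under $\Gamma$, and it is positive because $x$ lies outside the circumcircle of $abc$.

\begin{lemma}\label{lem:angles}
Almost surely there is $\kappa>0$ such that $\Theta(e)\ge\kappa|a-b||c-x|$ for every Delaunay edge of $\Pi$. Moreover, the Euclidean diameter of $B(a,2R(a))$ tends to $0$ as $|a|\to1$ in $\Pi$.
\end{lemma}

\begin{proof}
Let $\theta(a)$ be the least value of $\Theta$ on the edges at $a$. We first show that in $\Pi\cup\{0\}$,
\begin{equation}\label{eq:angle}
\PP\bigl(R(0)\le r,\ \theta(0)\le\eta\bigr)\le C\eta e^{12r}.
\end{equation}
Fix $a=0$ and $b,c\in\D$. The condition $\Theta\le\eta$ confines $\arg(x/(x-b))$ to an interval of length $\eta$. On $\D$ the gradient of this function has norm $|b|/(|x||x-b|)\ge|b|/2$. Its level sets lie on circles or lines, and have length at most $2\pi$ in $\D$. By the coarea formula, the admissible $x$ have Euclidean area at most $4\pi\eta/|b|$. This bound is integrable in $b$ and $c$. On $B(0,2r)$ the density of hyperbolic area is at most $4e^{4r}$. Counting triples $(b,c,x)$ by Mecke's formula gives \eqref{eq:angle}.

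Write $\delta=1-|a|$. Call $a\in\Pi$ exceptional if $e^{R(a)}>\delta^{-1/100}$ or $\theta(a)<\delta^{3/2}$. By \eqref{eq:tail}, \eqref{eq:angle} and Mecke's formula, the expected number of exceptional points is at most a constant times the Euclidean integral
\[
\int_\D\delta^{3/2-12/100}\,\delta^{-2}<\infty .
\]
In general $|y-a|\le(e^{d(a,y)}-1)\delta$. So if $a$ is not exceptional, $B(a,2R(a))$ lies within Euclidean distance $\delta^{0.98}$ of $a$. For an edge at such a point,
\[
|a-b||c-x|\le2\delta^{1.96}\le2\Theta(e).
\]
Only finitely many edges remain, and each has $\Theta(e)>0$.
\end{proof}

\subsection{Deformations that preserve the triangulation}
On the annulus $U=\{1/2\le|\zeta|\le2\}$ consider
\[
F_\eps(\zeta)=\zeta\exp\bigl(\eps(\zeta^2-\zeta^{-2})\bigr),\qquad\eps>0\text{ small}.
\]
This map commutes with the reflection $\zeta\mapsto\zeta^*=1/\bar\zeta$ and sends $U\cap\D$ into $\D$. On the circle it acts by $\vartheta\mapsto\vartheta+2\eps\sin2\vartheta$. That diffeomorphism has exactly four fixed points, so it is not M\"obius. Let $\Omega_0$ be the event, of positive probability, that $\Pi\subset U$.

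\begin{proposition}\label{prop:flex}
There is $\eps>0$ such that, conditionally on $\Omega_0$:
\begin{enumerate}
\item the law of $F_\eps(\Pi)$ is absolutely continuous with respect to the unconditioned law of $\Pi$;
\item with positive probability, $F_\eps$ induces an orientation-preserving isomorphism between the Delaunay triangulations of $\Pi$ and $F_\eps(\Pi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $F=F_\eps$. For small $\eps$ the function
\[
H(\zeta,\zeta')=\log\frac{F(\zeta)-F(\zeta')}{\zeta-\zeta'}
\]
is holomorphic and $O(\eps)$ on a fixed neighborhood of $U\times U$. In particular $F$ is injective on $U$. Two points of $U$ are joined in $U$ by a path of length comparable to their distance. So Cauchy's estimates give, for points of $U$,
\begin{align}
|H(b,c)-H(a,c)|&\le C\eps|a-b|,\label{eq:H1}\\
|H(b,c)-H(a,c)+H(a,x)-H(b,x)|&\le C\eps|a-b||c-x|.\label{eq:H2}
\end{align}

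By the reflection symmetry and \eqref{eq:H2}, the hyperbolic Jacobian of $F$ is
\[
\frac{|F'(\zeta)|^2(1-|\zeta|^2)^2}{(1-|F(\zeta)|^2)^2}
=\bigl|e^{H(\zeta,\zeta)+H(\zeta^*,\zeta^*)-2H(\zeta,\zeta^*)}\bigr|
=1+O\bigl((1-|\zeta|)^2\bigr).
\]
Thus, given $\Omega_0$, the process $F(\Pi)$ is Poisson, with an absolutely continuous intensity at finite total variation distance from $\lambda\area$. It can be obtained from a copy of $\Pi$ by an independent thinning and an independent Poisson addition, each of finite total intensity. By Mecke's formula, both operations preserve absolute continuity. This proves (1) for all small $\eps$.

Choose $\eps$ so small that $C\eps<1/2$ and that the event $\Omega_0\cap\{C\eps<\kappa\}$ has positive probability. Here $\kappa$ is the best constant in Lemma~\ref{lem:angles}. We prove that the conclusion of (2) holds almost surely on this event. Let $G$ be the triangulation of $\Pi$. Let $L_\eps:S(G)\to\D$ send each vertex $v$ to $F_\eps(v)$ and be Euclidean affine on each face.

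For a face $abc$, the angle $\alpha=\angle acb$ satisfies $\sin\alpha\ge|a-b|/2$, since the Euclidean circumradius is at most $1$. By \eqref{eq:H1}, applying $F$ changes the oriented angle by less than $\sin\alpha$. So $L_\eps$ preserves orientation on every face.

By the last assertion of Lemma~\ref{lem:angles}, the family $(L_t)_{0\le t\le\eps}$ is a proper homotopy, and so is the linear homotopy from $L_0$ to $p$. Hence $L_\eps$ is a proper branched covering of degree one, that is, a homeomorphism. Its straight triangles form a locally finite triangulation of $\D$.

By \eqref{eq:H2} and Lemma~\ref{lem:angles}, every edge of this triangulation still has $\Theta>0$. We now use Delaunay's classical argument. Given a triangle and a vertex $y$ outside it, join a generic point of the triangle to $y$ by a segment. The segment crosses finitely many edges. At each crossing, the power of $y$ with respect to the current circumcircle strictly decreases, and it ends at $0$. So $y$ lies outside the first circumcircle.

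All circumdisks therefore avoid $F(\Pi)$. By (1), almost surely none of them contains a horodisk, so they are all hyperbolic disks. Hence faces of $G$ are sent injectively to Delaunay faces of $F(\Pi)$. Every Delaunay face is obtained, because each edge has two faces and the dual graph is connected.
\end{proof}

\subsection{Proof of Theorem \ref{thm:poisson}}
\emph{The pairs $(p,z)$ and $(p,w)$.}
Let $f$ be $z$ or $w$, and let $\varphi_\Pi$ be the boundary map of $f\circ p^{-1}$. Suppose that the stretch is $1$. Then $\varphi_\Pi$ is almost surely M\"obius. By Proposition~\ref{prop:flex}(1), so is $\varphi_{F(\Pi)}$, where $F=F_\eps$.

The embedding $f$ is determined up to $\Gamma$ by the abstract triangulation. So on the event of Proposition~\ref{prop:flex}(2), there is $g\in\Gamma$ with $f_{F(\Pi)}(F(v))=gf_\Pi(v)$ for all $v\in\Pi$. Letting $v$ tend to the circle gives
\[
\varphi_{F(\Pi)}\circ F=g\circ\varphi_\Pi\quad\text{on }\partial\D .
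\]
Thus $F$ is M\"obius on the circle, a contradiction.

\smallskip
\emph{The pair $(w,z)$.}
With positive probability $\Pi$ has a vertex $v$ of degree three. For example, this happens if $B(0,1)$ contains exactly four points, close to the vertices and the center of a tiny equilateral triangle about $0$. The triangulation $G'$ of $\Pi\setminus\{v\}$ is obtained by merging the three faces at $v$ into one face $T$. Its packing is obtained by deleting the circle of $v$. So the packing embeddings $z$ and $z'$ agree on the common part $S_0=S(G')\setminus T$ of the two surfaces.

Suppose that $\tau(w,z)=1$. By Mecke's formula, almost sure properties of $\Pi$ also hold for every $\Pi\setminus\{v\}$. We can therefore normalize the conformal embeddings $w,w'$ so that $z\circ w^{-1}$ and $z'\circ(w')^{-1}$ are both the identity on the circle. Then $w'\circ w^{-1}$ is holomorphic on the connected set $w(S_0)$ and extends continuously to the identity on $\partial\D$. By reflection it is the identity.

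Thus the conformal homeomorphism $(w')^{-1}\circ w:S(G)\to S(G')$ is the identity on $S_0$. The logarithm of its derivative norm in the flat metrics is harmonic off a discrete set and vanishes on $S_0$. So it vanishes everywhere, and the map preserves flat area. But it sends three unit triangles onto one, a contradiction.

The inverse boundary maps are not M\"obius either. So all six stretches exceed $1$, and assertion (1) follows from Lemma~\ref{lem:singular}.

\smallskip
\emph{The random walk.}
We adapt the argument used for atoms of the exit measure in \cite{AHNR16}. Fix a packing $z$, and let $\psi$ be the boundary map of $p\circ z^{-1}$. By Theorem~\ref{thm:known}, $z(X_n)\to\Xi$, and hence $X_n\to\psi(\Xi)$. Let $\nu_v$ be the law of $\Xi$ for the walk from $v$. Let $a(v)$ be the $\nu_v^{\otimes4}$-measure of the quadruples whose absolute cross-ratio is preserved by $\psi$. This number does not depend on the normalizations. So $a(X_n)$ is stationary under the degree-biased law.

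Suppose that, with positive probability, there is an isometry $g$ for which $B=\{\psi=g\}$ has $\nu_\rho(B)>0$. We have $a(X_n)\ge\nu_{X_n}(B)^4$, and by L\'evy's zero--one law this tends to $1$ on $\{\Xi\in B\}$. By stationarity, $a(\rho)=1$ with positive probability. Since $\nu_\rho$ has full support, $\psi$ then preserves all absolute cross-ratios and is M\"obius. This has been excluded.

Therefore, almost surely, for every $g$ we have $\psi(\Xi)\ne g\Xi$ for almost every path. For such paths,
\[
d(X_n,gz(X_n))=d(0,X_n)+d(0,z(X_n))+O(1),
\]
and the positive speed in Theorem~\ref{thm:known} gives assertion (2).

Finally, unimodular marks $d(v,z(v))$ would be stationary along the walk under the degree-biased law, contradicting (2). An isometry-invariant marking is impossible too, since its Palm version is unimodular.\qed

\section{Dirichlet energy}

We prove Theorem~\ref{thm:energy}. Let $r(v)$ be the Euclidean radius of the circle of $v$. For adjacent vertices, $|c(u)-c(v)|=r(u)+r(v)$. So the energy is finite if and only if $\sum_v\deg(v)r(v)^2<\infty$. This event is $\Gamma$-invariant. If $t=d(0,z(v))$ and $h=h(v)$, then
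\begin{equation}\label{eq:radius}
r(v)=\frac12\Bigl(\tanh\frac{t+h}2-\tanh\frac{t-h}2\Bigr)=\frac{\sinh h}{\cosh t+\cosh h}.
\end{equation}

\subsection{Sufficiency of the moment of order $3/2$}
Use \eqref{eq:campbell} with $f_1=f_2=z$, and substitute $s=\cosh t$. With the radius bound of Theorem~\ref{thm:schwarz}, we get
\begin{align*}
\E_\Q\sum_v\min\{1,\deg(v)r(v)^2\}
&\le\frac{2\pi}A\,\E\int_0^\infty\min\Bigl\{1,\frac{\deg(\rho)\sinh^2h(\rho)}{s^2}\Bigr\}ds\\
&=\frac{4\pi}A\,\E\bigl[\deg(\rho)^{1/2}\sinh h(\rho)\bigr]\le\frac2A\,\E[\deg(\rho)^{3/2}].
\end{align*}
The truncated sum is thus almost surely finite. Only finitely many of its terms are then truncated, so the full sum is finite.

\subsection{Sharpness}
We may assume $1\le q<3/2$. Choose $\alpha\in(q-1,1/2)$, then $K\in(1,1/(2\alpha))$, and then an integer $k>22$ with $\sqrt{k/(k-6)}<K$. Let $G_0$ be the $k$-regular triangulation. Give its vertices independent labels $N(v)$ with $\PP(N\ge n)=n^{-\alpha}$ for integers $n\ge1$.

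Let $G$ be the simply connected regular branched cover of $G_0$ with local degree $N(v)$ over $v$. It exists, and is a plane, by uniformization with prescribed branching \cite[\S IV.9]{FK92}. Its degrees are $kN(v)>6$, so Euler's formula shows that it is simple.

Root $G$ at a lift of a fixed oriented edge. Consider two operations on the root: reversing it, and rotating it about its tail. Both preserve the law, because $G_0$ is transitive on oriented edges. They are bijections that generate a transitive action on the oriented edges of $G$. Decomposing a transport according to the first word that carries sender to receiver gives the mass transport principle for oriented edges. Biasing by the inverse degree of the tail now gives a unimodular law. It is ergodic because the labels are independent, and
\[
\E[\deg(\rho)^q]=\frac{\E[(kN)^{q-1}]}{\E[(kN)^{-1}]}<\infty .
\]
By Theorem~\ref{thm:known}, $G$ has a packing with carrier $\D$.

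All its hyperbolic radii exceed $1$. Indeed, if $h\le1$, a disk of radius $2h$ contains at most $22$ disjoint disks of radius $h/2$, by comparing areas. So a circle of radius $h\le1$ has a neighbor of radius at most $h/2$. Iterating would give infinitely many circles in a bounded set.

Next we count cusp regions in $X(G_0)$. View $S(G_0)$ as $\D$ through its conformal embedding, and let $\sigma$ be the ratio of the cusped metric to the hyperbolic metric. By Lemma~\ref{lem:area}, the average of $\sigma^2$ over a cell is $k/(k-6)$. Take a hyperbolic segment of length $t$, with uniform starting point in a fixed cell and uniform direction. The geodesic flow preserves Liouville measure, so its expected cusped length is at most $t\sqrt{k/(k-6)}$. By Markov's inequality, this length is at most $Kt$ with probability bounded away from $0$.

The endpoint of the segment lies in any given cell with probability at most $Ce^{-t}$. In $X(G_0)$, each cell has compact boundary and lies within bounded distance of its cusp region. Hence at least $ce^t$ cusp regions are within distance $Kt+C$ of a fixed base point.

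The probability that all their labels are below $e^{2Kt}$ is at most $\exp(-c'e^{(1-2\alpha K)t})$, which is summable over integers $t$. Paths lift isometrically from $X(G_0)$ to $X(G)$. So almost surely, for all large $t$, some vertex $v_t$ of $G$ has degree at least $e^{2Kt}$ and has its cusp region within distance $Kt+C$ of a lifted base point.

Normalize $z$ to send that point to $0$. By Theorem~\ref{thm:schwarz}, $d(0,z(v_t))\le h(v_t)+Kt+C$. Since $h(v_t)>1$, formula \eqref{eq:radius} gives $r(v_t)\ge ce^{-Kt}$. Thus $\deg(v_t)r(v_t)^2\ge c^2$. The degrees of the $v_t$ tend to infinity, so infinitely many of them are distinct, and the energy is infinite.\qed

\section{Related topics}

\noindent\textbf{\emph{1. Uniform distortion.}}
Theorem~\ref{thm:distortion} gives continuity at every boundary point, but its linear estimate concerns almost every direction. We have not proved a linear estimate that holds in all directions at once. It would be interesting to know which degree tails make $\varphi$ and $\varphi^{-1}$ H\"older continuous.

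\medskip
\noindent\textbf{\emph{2. Nearly flat triangulations.}}
The bound $\sqrt{m/(m-6)}$ tends to the optimal value $1$ as $m\to\infty$. We do not know the order of the largest possible stretch as $m\downarrow6$.

\medskip
\noindent\textbf{\emph{3. Dependence on the intensity.}}
For the Poisson--Delaunay triangulation our results give
\[
1<\tau(w,z)\le\sqrt{1+2\pi\lambda},
\]
so this stretch tends to $1$ as $\lambda\to0$. The homogenization theorem of \cite{IM19} suggests the same behavior at the other extreme.

\begin{conjecture}
The stretch between any two of $p,z,w$ tends to $1$ as $\lambda\to\infty$.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{AL07}
D. Aldous and R. Lyons,
Processes on unimodular random networks,
\emph{Electron. J. Probab.} \textbf{12} (2007), 1454--1508.

\bibitem{AHNR16}
O. Angel, T. Hutchcroft, A. Nachmias, and G. Ray,
Unimodular hyperbolic triangulations: circle packing and random walk,
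\emph{Invent. Math.} \textbf{206} (2016), 229--268.

\bibitem{AHNR18}
O. Angel, T. Hutchcroft, A. Nachmias, and G. Ray,
Hyperbolic and parabolic unimodular random maps,
\emph{Geom. Funct. Anal.} \textbf{28} (2018), 879--942.

\bibitem{BFS13}
U. Bader, A. Furman, and R. Sauer,
Integrable measure equivalence and rigidity of hyperbolic lattices,
\emph{Invent. Math.} \textbf{194} (2013), 313--379.

\bibitem{BeSt91}
A. F. Beardon and K. Stephenson,
The Schwarz--Pick lemma for circle packings,
\emph{Illinois J. Math.} \textbf{35} (1991), 577--606.

\bibitem{BPP18}
I. Benjamini, E. Paquette, and J. Pfeffer,
Anchored expansion, speed and the Poisson--Voronoi tessellation in symmetric spaces,
\emph{Ann. Probab.} \textbf{46} (2018), 1917--1956.

\bibitem{BS96}
I. Benjamini and O. Schramm,
Harmonic functions on planar and almost planar graphs and manifolds, via circle packings,
\emph{Invent. Math.} \textbf{126} (1996), 565--587.

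\bibitem{BS98}
I. Benjamini and O. Schramm,
Conformal invariance of Voronoi percolation,
\emph{Comm. Math. Phys.} \textbf{197} (1998), 75--107.

\bibitem{BS01}
I. Benjamini and O. Schramm,
Percolation in the hyperbolic plane,
\emph{J. Amer. Math. Soc.} \textbf{14} (2001), 487--507.

\bibitem{Bon88}
F. Bonahon,
The geometry of Teichm\"uller space via geodesic currents,
\emph{Invent. Math.} \textbf{92} (1988), 139--162.

\bibitem{BM04}
R. Brooks and E. Makover,
Random construction of Riemann surfaces,
\emph{J. Differential Geom.} \textbf{68} (2004), 121--157.

\bibitem{FK92}
H. M. Farkas and I. Kra,
\emph{Riemann surfaces}, 2nd ed., Springer, New York, 1992.

\bibitem{HS93}
Z.-X. He and O. Schramm,
Fixed points, Koebe uniformization and circle packings,
\emph{Ann. of Math. (2)} \textbf{137} (1993), 369--406.

\bibitem{HY26}
N. Holden and P. Yu,
The circle packing and Riemann uniformization embedding of the tree-weighted planar maps converges to Liouville quantum gravity,
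preprint (2026), arXiv:2610.10505.

\bibitem{IM19}
O. Ivrii and V. Markovi\'c,
Homogenization of random quasiconformal mappings and random Delauney triangulations,
preprint (2019), arXiv:1905.07932.

\bibitem{Kai89}
V. A. Kaimanovich,
Lyapunov exponents, symmetric spaces, and a multiplicative ergodic theorem for semisimple Lie groups,
\emph{J. Soviet Math.} \textbf{47} (1989), 2387--2398.

\bibitem{LP18}
G. Last and M. Penrose,
\emph{Lectures on the Poisson process}, Cambridge Univ. Press, Cambridge, 2018.

\bibitem{Moo66}
C. C. Moore,
Ergodicity of flows on homogeneous spaces,
\emph{Amer. J. Math.} \textbf{88} (1966), 154--178.

\bibitem{Mos73}
G. D. Mostow,
\emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Stud. \textbf{78}, Princeton Univ. Press, 1973.

\bibitem{Sch91}
O. Schramm,
Rigidity of infinite (circle) packings,
\emph{J. Amer. Math. Soc.} \textbf{4} (1991), 127--149.

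\end{thebibliography}
\end{document}
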